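\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bs}{\backslash}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title{\scshape The Voronoi formula and Dirichlet series of second moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Twist a fixed cusp form on $\GL(N)$ by the spectrum of $\GL(N-2)$ of level $q$, and take the second moment of the $L$-functions. We prove that these moments are the coefficients of a Dirichlet series which is meromorphic on the whole plane. In every rank this gives an asymptotic formula over $q$ with a secondary term and a square-root error. For Dirichlet twists on $\GL(3)$ the secondary term is governed by the adjoint central value. We also obtain an exact formula for $\GL(N)\times\GL(N-1)$ at each level. Both results come from a theta lift to $\SL(2)$.
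\end{abstract}

\section{Introduction}

The Voronoi formula on $\GL(3)$ is a system of functional equations for the series
\begin{equation}\label{eq:add}
L_d(s,a/c)=\sum_{n=1}^\infty \frac{A(d,n)}{n^s}\,e\Bigl(\frac{\overline an}{c}\Bigr),\qquad e(x)=\exp(2\pi ix).
\end{equation}
Miller and Schmid \cite{MS1,MS2} found it by Fourier analysis on the Heisenberg group. K{\i}ral and Zhou \cite{KZ} derived it, in every rank, from the functional equations of the Dirichlet twists, and showed that the formulas for different $c$ and $d$ must be treated together. Applications depend on the size of these twists, and the basic measure of their size is the second moment over the moduli.

For Dirichlet twists in degree three, Conrey, Iwaniec and Soundararajan \cite{CIS1,CIS2} evaluated such moments by the asymptotic large sieve. For the sixth moment of Dirichlet $L$-functions, a family of size $Q^2$, their error term is $O(Q^{19/10+\varepsilon})$. The central point is treated in \cite{CLMR}, and twists by $\GL(2)$ in \cite{CL}. In general rank, second moments have been studied by period integrals for $\GL(N)\times\GL(N)$ in \cite{Blomer,Jana} and for $\GL(N)\times\GL(N-1)$ in \cite{DGG,LLY}. The heuristic of \cite{CFKRS} suggests an error of about the square root of the size of the family. But there may be larger secondary terms, as in the third moment of quadratic Dirichlet $L$-functions \cite{DGH,DW}; see also \cite{HB} for a term of size $q^{1/2}$ at each modulus. To find them one needs to continue the Dirichlet series of the moments well beyond its first pole.

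In this article we continue that series to the whole plane for $\GL(N)\times\GL(N-2)$, for every $N\ge3$. The twists run over all conductors and all central characters. We obtain the moment up to the square root of the size of the family. No bound towards the Ramanujan conjecture on $\GL(N)$ or $\GL(N-2)$ is used.

The method is as follows. The moment of level $q$ is the squared norm of the part of a cusp form $\varphi$ on which the centre of the Heisenberg group acts with frequency $q$. A sum over $q$ is therefore a period of $|\varphi|^2$ over the stabilizer of a row $v$ and a column $u$ with $vu=0$. This period occurs in the constant term of the theta lift of $|\varphi|^2$ for the quadratic form $vu$. The lift lives on $\SL(2,\Z)\bs\SL(2,\R)$ whatever $N$ is, and we finish with the classical Rankin--Selberg method.
\medskip

We now state the results. Let $\pi$ be a unitary cuspidal representation of $\GL(N,\A)$ over $\Q$, unramified at every prime. Let $\psi$ be the standard character of $\A/\Q$, let $U_m\subset\GL(m)$ be the upper unipotent group, and let $W_\fin$ be the spherical Whittaker function of $\pi$ on the finite adeles, with $W_\fin(1)=1$. Integral points have volume one at each prime. Write $[H]=H(\Q)\bs H(\A)$ and $\phi_m(c)=c^m\prod_{p|c}(1-p^{-m})$.

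Let $m$ be $N-2$ or $N-1$, and fix a nonzero test function $\omega\in C_c^\infty(U_m(\R)\bs\GL(m,\R),\psi)$. For $h\in\GL(m,\A_\fin)$ with lower right entry $h_{mm}$, put
\begin{align*}
\cW_{c,d}(h)&=\psi(h_{mm}/c)\,d^{(N-1)/2}|\det h|^{-1/2}\,W_\fin(\diag(dh,d,1))&&(m=N-2),\\
\cW_{c,1}(h)&=\psi(h_{mm}/c)\,W_\fin(\diag(h,1))&&(m=N-1).
\end{align*}
The analogue of a smoothed sum \eqref{eq:add} is the function
\[
P_{c,d}(h)=\sum_{\gamma\in U_m(\Q)\bs\GL(m,\Q)}\omega(\gamma h_\infty)\,\cW_{c,d}(\gamma h_\fin)
\]
on $[\GL(m)]$. With norms in $L^2([\GL(m)])$, define
\[
M_{N-2}(q)=\sum_{cd=q}\phi_{N-2}(c)\|P_{c,d}\|^2,\qquad M_{N-1}(q)=\phi_{N-1}(q)\|P_{q,1}\|^2 .
\]
These are second moments. We show in Proposition \ref{prop:spec} that
\begin{equation}\label{eq:spec}
M_m(q)=\int |L(\tfrac12,\pi\times\tau)|^2\,\cH_q(\tau)\,d\tau .
\end{equation}
The integral is over the generic spectrum of $L^2([\GL(m)])$ of conductor dividing $q$; it includes the twists by $|\det|^{it}$. The weight $\cH_q$ is nonnegative. When $\tau$ has conductor exactly $q$, it is the harmonic weight
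\begin{equation}\label{eq:weight}
\cH_q(\tau)=\frac{q^m}{\phi_m(q)}\sum_f\Bigl|\int_{U_m(\R)\bs\GL(m,\R)}\omega(h)W_f(h)\,dh\Bigr|^2 .
\end{equation}
Here $f$ runs over an orthonormal basis of newforms in $\tau$, and $W_f$ is its $\overline\psi$-Whittaker function. The family of conductor at most $Q$ has size $Q^{m+1}$; compare \cite{BM}. Put
\[
\mathcal Q(w)=w^2(w-N+1)^2(w-N/2)\,\zeta(w)^2\zeta(2w-N+2).
\]

\begin{theorem}[Second moment for $\GL(N)\times\GL(N-2)$]\label{thm:main}
The series $Z(w)=\sum_{q\ge1}M_{N-2}(q)q^{-w}$ converges for $\Re(w)>N-1$, and $\mathcal Q(w)Z(w)$ extends to an entire function. There are constants $\mathfrak a>0$, $\mathfrak b$, $\mathfrak c$, depending on $\pi$ and $\omega$, such that for every $V\in C_c^\infty(0,\infty)$
\begin{equation}\label{eq:main}
\sum_{q}M_{N-2}(q)V\Bigl(\frac qQ\Bigr)=\int_0^\infty V\Bigl(\frac xQ\Bigr)\Bigl(x^{N-1}(\mathfrak a\log x+\mathfrak b)+\mathfrak c\,x^{N/2}\Bigr)\frac{dx}x+O\bigl(Q^{(N-1)/2}\bigr).
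\end{equation}
Under the Riemann hypothesis for $\zeta(s)$ alone, the error is $O(Q^{(N-1)/2-1/4+\varepsilon})$.
\end{theorem}

Implied constants depend on $\pi$, $\varepsilon$ and the test functions. The constant $\mathfrak c$ is an integral against a degenerate Eisenstein series (Proposition \ref{prop:sec}). For $N=3$ we can say when it vanishes. Write $L(s,\pi\times\widetilde\pi)=\zeta(s)L(s,\pi,\mathrm{Ad})$.

\begin{theorem}[The secondary term]\label{thm:sec}
If $N=3$ and $\pi_\infty$ is tempered, then $\mathfrak c$ is a positive multiple of $L(\frac12,\pi,\mathrm{Ad})$.
\end{theorem}

For $m=N-1$ no average over the level is needed. Let $d_2$ be the divisor function and $r_c(D)$ the Ramanujan sum. Let $\mathcal X$ be the nonconstant spectrum of $\SL(2,\Z)\bs\SL(2,\R)$, with normalized Hecke eigenvalues $\lambda_\rho(D)$ for $\rho\in\mathcal X$.

\begin{theorem}[Second moment for $\GL(N)\times\GL(N-1)$]\label{thm:level}
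There are constants $\mathfrak a'>0$, $\mathfrak b'$ and a finite complex measure $\mu$ on $\mathcal X$ such that for every $D\ge1$
\begin{equation}\label{eq:level}
\sum_{q|D}d_2\Bigl(\frac Dq\Bigr)M_{N-1}(q)=D^{N-1}\sum_{c=1}^\infty\frac{r_c(D)}{c^N}\Bigl(\mathfrak a'\log\frac D{c^2}+\mathfrak b'\Bigr)+D^{(N-1)/2}\int_{\mathcal X}\lambda_\rho(D)\,d\mu(\rho).
\end{equation}
The last term is $O(D^{(N-1)/2+7/64+\varepsilon})$.
\end{theorem}

M\"obius inversion gives $M_{N-1}(q)$ itself with the same error. Theorem \ref{thm:level} is a counterpart in the level aspect of the identity of Diaconu, Garrett and Goldfeld \cite{DGG}, who observed that only cuspidal data on $\GL(2)$ occur on the dual side of such a moment.

The analytic part of the proof uses only the rapid decay of $|\varphi|^2$, so we state it for general functions. Put $G=\GL(N,\R)$, $G^1=\{g:|\det g|=1\}$ and $\Gamma=\GL(N,\Z)$. Let $\cS$ be the Fr\'echet space of smooth functions on $\Gamma\,\R_{>0}\bs G$ whose right derivatives of all orders are rapidly decreasing. Put $\langle F\rangle=\int_{\Gamma\bs G^1}F$, and
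\[
J=\left\{\begin{pmatrix}h&0&*\\ *&1&*\\0&0&1\end{pmatrix}:h\in\GL(N-2)\right\},\qquad t_y=\diag(1,\dots,1,y,1),\qquad n_c=1+c^{-1}E_{N-1,N}.
\]
Let $\Gamma^c\subset\GL(N-1,\Z)$ consist of the matrices with last column $(0,\dots,0,1)^t$ modulo $c$. Define
\[
F^J(g)=\int_{J(\Z)\bs J(\R)}F(jg)\,dj,\qquad F^c(g)=\int_{\Gamma^c\bs\GL(N-1,\R)}F(n_c\diag(h,1)g)\,dh .
\]

\begin{theorem}\label{thm:general}
Let $F\in\cS$.
\begin{enumerate}
\item[(i)] The integral $R_F(w)=\int_0^\infty F^J(t_y)\,y^{w+1-N}\,dy/y$ converges absolutely for $\Re(w)\gg1$. The product $\mathcal Q(w)R_F(w)$ is entire and rapidly decreasing in vertical strips. The coefficient of $(w-N+1)^{-2}$ in $R_F(w)$ is a positive constant times $\langle F\rangle$.
\item[(ii)] Formula \eqref{eq:level} holds with $F^q(1)$ in place of $M_{N-1}(q)$, and with $\mathfrak a'$ a positive constant times $\langle F\rangle$.
\end{enumerate}
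\end{theorem}

\begin{remark}[The structure of this article]
Theorem \ref{thm:main} is the main result. Section \ref{sec:back} proves \eqref{eq:spec} and recalls the Rankin--Selberg method. The theta lift is constructed in Section \ref{sec:theta}, and Theorem \ref{thm:general} is proved in Section \ref{sec:general}. Theorems \ref{thm:main} and \ref{thm:level} follow in Section \ref{sec:periods}, and Theorem \ref{thm:sec} in Section \ref{sec:sec}.
\end{remark}

\begin{remark}
The moments \eqref{eq:spec} contain the oldforms, the continuous spectrum and the integral over $t$. We do not remove these. We do not treat $m<N-2$, so Dirichlet twists are covered only for $N=3$. For $N\ge4$ we do not decide when $\mathfrak c\ne0$.
\end{remark}

\begin{example}[Dirichlet twists on $\GL(3)$]
Let $N=3$, and let $\omega$ be supported on the positive reals, with Mellin transform $\widetilde\omega$. By Plancherel's formula,
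\[
M_1(q)=\frac1{2\pi}\sum_{cd=q}\ \sideset{}{^*}\sum_{a\bmod c}\int_\R|L_d(\tfrac12+it,a/c)|^2\,|\widetilde\omega(it)|^2\,dt .
\]
This is the mean square of the left sides of all the Voronoi formulas with $cd=q$. A primitive character modulo $q$ contributes $|L(\frac12+it,\pi\times\chi)|^2q/\phi_1(q)$ to the integrand. The three terms in \eqref{eq:main} have sizes $Q^2\log Q$, $Q^{3/2}$ and $O(Q)$.
\end{example}

\begin{example}[Symmetric squares]
Let $\pi=\mathrm{Sym}^2f$ for a holomorphic Hecke cusp form $f$ on $\SL(2,\Z)$. Then $\pi_\infty$ is tempered. The term of size $Q^{3/2}$ is present exactly when $L(\frac12,\mathrm{Sym}^2f)L(\frac12,\mathrm{Sym}^4f)\ne0$.
\end{example}

\begin{example}[$\GL(4)\times\GL(2)$]
For $N=4$ we average $L$-functions of degree eight over forms on $\GL(2)$ of every level and nebentypus. The three terms have sizes $Q^3\log Q$, $Q^2$ and $O(Q^{3/2})$.
\end{example}

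We end with the origin of the construction. Kohnen and Skoruppa \cite{KS} continued the Dirichlet series of Petersson norms of the Fourier--Jacobi coefficients of a Siegel cusp form. The series $Z(w)$ is an analogue for $\GL(N)$, where the norms turn out to be second moments. Our treatment of a growing function on $\SL(2)$ follows Zagier \cite{Zagier}, and the use of a differential operator to remove the growth comes from Kudla and Rallis \cite{KR}.

\section{Background on Rankin--Selberg integrals}\label{sec:back}

We use two general facts.
\begin{enumerate}
\item[(K)] Every function in $C_c^\infty(U_{N-1}(\R)\bs\GL(N-1,\R),\psi)$ has the form $g\mapsto W_\infty(\diag(g,1))$ for a smooth Whittaker function $W_\infty$ of $\pi_\infty$ (see \cite{Jacquet,Kemarsky}).
\item[(DM)] In a smooth Fr\'echet representation of a Lie group, every vector is a finite sum of vectors $\int\beta(g)\,g\xi\,dg$ with $\beta$ smooth and compactly supported \cite{DM}.
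\end{enumerate}
For functions on a group we write $(F*\beta)(x)=\int F(xg)\beta(g)\,dg$. The standard row vectors are $e_i$.

\begin{proposition}\label{prop:spec}
The functions $P_{c,d}$ are rapidly decreasing on $[\GL(m)]$, and \eqref{eq:spec} and \eqref{eq:weight} hold.
\end{proposition}

\begin{proof}
The function $|\det h|^{(N-m-1)/2}\cW_{c,d}(h)$ is a constant times the restriction to $\GL(m)$ of a right translate of $W_\fin$. By (K), $|\det h|^{(N-m-1)/2}\omega(h)$ is the restriction of some $W_\infty$. So $P_{c,d}$ is the projection to $\GL(m)$ of a cusp form in $\pi$ that occurs in Rankin--Selberg theory. It is rapidly decreasing, and for an automorphic form $f$ on $\GL(m)$ the entire function $\int P_{c,d}\,f\,|\det|^{s-1/2}$ equals
\begin{equation}\label{eq:zeta}
\int_{U_m(\A)\bs\GL(m,\A)}\omega(h_\infty)\cW_{c,d}(h_\fin)W_f(h)|\det h|^{s-1/2}\,dh
\end{equation}
for $\Re(s)\gg1$; see \cite{Cogdell}. This vanishes if $f$ is not generic. If $f$ lies in a generic $\tau$, it is $L(s,\pi\times\tau)$ times an entire function, by \cite{JPSS2} and the compact support of $\omega$.

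Let $K=\GL(m,\widehat\Z)$. Let $K^c$ and $K_1(c)$ be the stabilizers modulo $c$ of the column $e_m^t$ and of the row $e_m$. The last row of $h$ is integral on the support of $\cW_{c,d}$, so $P_{c,d}$ is fixed by $K^c$. The transpose inverse exchanges $K^c$ and $K_1(c)$, and $\tau$ and $\widetilde\tau$ have the same conductor. By \cite{JPSS1}, $\tau$ has vectors fixed by either group exactly when its conductor divides $c$. Plancherel's formula on $[\GL(m)]$ now gives \eqref{eq:spec}.

Suppose that $\tau$ has conductor $q$. Only $c=q$, $d=1$ contributes. For $f\in\tau$ fixed by $K^q$ and a row $y$ modulo $q$, put
\[
f_y=\int_K\psi(yke_m^t/q)\,\tau(k)f\,dk .
\]
Then $\tau(k)f_y=f_{yk^{-1}}$. If $y$ is imprimitive, its stabilizer is conjugate to $K_1(q')$ for a proper divisor $q'$ of $q$, so $f_y=0$. The vector $\tau(k)f$ depends only on the primitive column $ke_m^t$ modulo $q$. Hence Parseval's formula gives $\sum_y\|f_y\|^2=q^m\phi_m(q)^{-1}\|f\|^2$. The $\phi_m(q)$ primitive rows contribute equally. Therefore
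\[
f\longmapsto f^*=\phi_m(q)q^{-m/2}f_{e_m}
\]
is an isometry into the newforms. It is onto, since both fixed spaces in $\tau_\fin$ are lines.

In the finite part of \eqref{eq:zeta} write $h=ak$, where the entries of the diagonal matrix $a$ at each prime $p$ are powers of $p$. The integral over $k$ replaces $f$ by $f_{a_me_m}$. So $a_m=1$ at each $p|q$, and $f$ is replaced by $q^{m/2}\phi_m(q)^{-1}f^*$. At these primes, the new Whittaker function at $\diag(p^{\lambda_1},\dots,p^{\lambda_{m-1}},1)$ is given by Shintani's formula in the inverse roots of $L(s,\tau_p)^{-1}$ \cite{Matringe,Miyauchi}. Cauchy's identity for Schur polynomials then gives the local factor $L(s,\pi_p\times\tau_p)$, as it does at the other primes. Thus
\[
\int P_{q,1}\,f=q^{m/2}\phi_m(q)^{-1}L(\tfrac12,\pi\times\tau)\int\omega\,W_{f^*},
\]
which proves \eqref{eq:weight}.
\end{proof}

Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $a(y)=\diag(y^{1/2},y^{-1/2})$ and $\mathcal Y=\SL(2,\Z)\bs\SL(2,\R)$. For a function $T$ that is left invariant under $n(\Z)$, put
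\[
T_D(y)=\int_0^1T(n(x)a(y))\,e(-Dx)\,dx .
\]

\begin{lemma}\label{lem:RS}
Let $T$ and all its right derivatives be rapidly decreasing on $\mathcal Y$. For $\Re(s)>1$ put $R(T,s)=\int_0^\infty T_0(y)y^{s-1}\,dy/y$. Then $(s-1)\zeta(2s)R(T,s)$ is entire and rapidly decreasing in vertical strips. The residue of $R(T,s)$ at $s=1$ is the mean value of $T$.
\end{lemma}

\begin{proof}
By (DM) we may assume $T=T'*\beta$. Define $\beta^\flat\in C_c^\infty(\R^2\setminus\{0\})$ by $\beta^\flat(e_2\sigma)=\int\beta(n(x)\sigma)\,dx$. Use the Haar measure given by $dx$ and Lebesgue measure in $e_2\sigma$, for which $\mathcal Y$ has volume $\zeta(2)$. Unfolding gives
\[
\zeta(2s)R(T,s)=\int_0^\infty\Bigl(\int_{\mathcal Y}T'(\sigma)\sum_{\xi\in\Z^2}\beta^\flat(\sqrt y\,\xi\sigma)\,d\sigma\Bigr)y^s\frac{dy}y .
\]
The inner integral is rapidly decreasing as $y\to\infty$. As $y\to0$, Poisson summation shows that it is $y^{-1}\int_{\mathcal Y}T+O(y^A)$ for every $A$. Both estimates may be differentiated, and the lemma follows.
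\end{proof}

\begin{lemma}\label{lem:hecke}
Let $T$ and all its right derivatives be bounded on $\mathcal Y$. There is a finite complex measure $\mu$ on $\mathcal X$ with $T_D(1/D)=D^{-1/2}\int\lambda_\rho(D)\,d\mu(\rho)$ for all $D\ge1$.
\end{lemma}

\begin{proof}
The functional $\ell(T)=T_1(1)$ kills constants and is continuous on a Sobolev space of $\mathcal Y$. If $\mathbf T_D$ is the normalized Hecke operator, its upper triangular coset representatives give $\ell(\mathbf T_DT)=D^{1/2}T_D(1/D)$. The spectral projections $\mathbf P(B)$, for $B\subset\mathcal X$, commute with right translation. So they form a projection-valued measure on the Sobolev space. Take $\mu(B)=\ell(\mathbf P(B)T)$.
\end{proof}

\section{The second moments}

\subsection{The theta lift}\label{sec:theta}

The group $G$ acts on pairs of a row and a column by $(v,u)\cdot g=(vg,g^{-1}u)$, preserving $vu$. For a Schwartz function $\Phi(v,u)$ define a function on $2\times N$ matrices by
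\[
\Phi^\sharp\binom{v'}{v}=\int_{\R^N}\Phi(v,u)e(-v'u)\,du .
\]
For $\sigma\in\SL(2,\R)$ define $\Phi_\sigma$ by $\Phi_\sigma^\sharp(X)=\Phi^\sharp(\sigma^{-1}X)$. With $w_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, we have
\begin{equation}\label{eq:weil}
\Phi_{n(x)a(y)\sigma}(v,u)=y^{N/2}e(x\,vu)\,\Phi_\sigma(\sqrt y\,v,\sqrt y\,u),\qquad \Phi_{w_0\sigma}(0,0)=\iint\Phi_\sigma .
\end{equation}
Poisson summation in $u$ gives
\begin{equation}\label{eq:theta}
\theta(\sigma,g):=\sum_{v,u\in\Z^N}\Phi_\sigma(vg,g^{-1}u)=|\det g|\sum_{X\in M_{2\times N}(\Z)}\Phi^\sharp(\sigma^{-1}Xg).
\end{equation}
So $\theta$ is left invariant under $\SL(2,\Z)\times\Gamma$.

Let $F\in\cS$ and $z\in\C$. The integral of $F(g)\theta(\sigma,g)|\det g|^z$ diverges along the centre, so we first omit the terms with $v=0$ or $u=0$:
\[
\Theta^*(\sigma,z)=\int_{\Gamma\bs G}F(g)|\det g|^z\sum_{v\ne0,\ u\ne0}\Phi_\sigma(vg,g^{-1}u)\,dg .
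\]
Write $g=t^{1/N}g_1$ with $g_1\in G^1$ and $dg=dg_1\,dt/t$. Let $\|g_1\|$ be the larger of the operator norms of $g_1$ and $g_1^{-1}$. For nonzero integral $v,u$,
\[
|vg|+|g^{-1}u|\ \ge\ \|g_1\|^{-1}\max(t,t^{-1})^{1/(3N)}(|v||u|)^{1/3}.
\]
Hence $\Theta^*$ converges absolutely and is entire in $z$. For every sufficiently large $A$ we also get
\begin{equation}\label{eq:decay}
\Theta^*(n(x)a(y)k,z)\ll y^{-A}\qquad(y>0,\ k\in\mathrm{SO}(2)),
\end{equation}
locally uniformly in $z$, even with absolute values inside. Right derivatives in $\sigma$ only change $\Phi$, so they satisfy \eqref{eq:decay} too.

\begin{proposition}\label{prop:theta}
Put $s_1=N(1-z)/2$ and $s_2=N(1+z)/2$. There are smooth functions $I_1,I_2$ of $\sigma$, meromorphic in $z$, with
$I_j(\pm n(x)a(y)\sigma,z)=y^{s_j}I_j(\sigma,z)$, such that
\[
\Theta=\Theta^*+I_1+I_2
\]
is left invariant under $\SL(2,\Z)$. The sum $I_1+I_2$ is holomorphic at $z=0$, and its value $I$ there satisfies
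\begin{equation}\label{eq:I}
I(n(x)a(y)\sigma)=y^{N/2}\bigl(I(\sigma)+N\langle F\rangle\,\Phi_\sigma(0,0)\log y\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Consider functions of $t>0$ which, at each of $0$ and $\infty$, equal a finite sum of powers plus a rapidly decreasing function. Define the Mellin transform of such a function by continuing the integrals over $(0,1)$ and $(1,\infty)$ separately and adding them. This transform is linear and kills pure powers.

Put $\vartheta(t)=\int_{\Gamma\bs G^1}F(g_1)\theta(\sigma,t^{1/N}g_1)\,dg_1$, and split the sum over $(v,u)$ into four parts. The term $v=u=0$ is constant in $t$. The terms with $v\neq0$ and $u\ne0$ have transform $\Theta^*$. The terms with $v\ne0=u$ are rapidly decreasing as $t\to\infty$. As $t\to0$, Poisson summation shows that they give
\[
\langle F\rangle\Bigl(t^{-1}\int\Phi_\sigma(v,0)\,dv-\Phi_\sigma(0,0)\Bigr)+O(t^A).
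\]
Their transform $I_1$ therefore has residue $-\langle F\rangle\Phi_\sigma(0,0)$ at $z=0$. The terms with $v=0\ne u$ behave in the same way with $t$ inverted. Their transform $I_2$ has the opposite residue.

So $\Theta$ is the transform of $\vartheta$, and it is invariant by \eqref{eq:theta}. The homogeneity of $I_j$ follows from \eqref{eq:weil} by rescaling $t$. Expanding $y^{s_j}$ at $z=0$ gives \eqref{eq:I}.
\end{proof}

We remove the growth of $\Theta$ in two ways. Let $\Delta$ be the Casimir operator, normalized to act on constant terms as $y^2\partial_y^2$. Put $\lambda_j=s_j(s_j-1)$ and
\[
\Theta^\dagger=(\Delta-\lambda_1)(\Delta-\lambda_2)\Theta=(\Delta-\lambda_1)(\Delta-\lambda_2)\Theta^* .
\]
The first expression is a function on $\mathcal Y$. The second is entire in $z$, and is rapidly decreasing with all its derivatives by \eqref{eq:decay}.

Next let $z=0$. Since $N/2>1$, the Eisenstein series
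\[
E(\sigma)=\sum_{\gamma\in\pm n(\Z)\bs\SL(2,\Z)}I(\gamma\sigma)
\]
converges absolutely. On a Siegel set, $E-I$ and its derivatives are $O(y^{1-N/2+\varepsilon})$. Therefore
\begin{equation}\label{eq:split}
\Theta^*=(E-I)+\Theta^\circ,
\end{equation}
where $\Theta^\circ=\Theta-E$ is bounded on $\mathcal Y$ with all its derivatives. The Bruhat decomposition and \eqref{eq:I} give, for all $D\in\Z$,
\begin{equation}\label{eq:eis}
(E-I)_D(y)=y^{1-N/2}\sum_{c=1}^\infty\frac{r_c(D)}{c^N}\Bigl(B_0(Dy)-N\langle F\rangle B_1(Dy)\log(c^2y)\Bigr).
\end{equation}
Here $B_0(\xi)=\int I(w_0n(x))e(-\xi x)\,dx$, and by \eqref{eq:weil}
\[
B_1(\xi)=\int\Phi_{w_0n(x)}(0,0)e(-\xi x)\,dx=\iint\Phi(v,u)\,\delta(vu-\xi)\,dv\,du .
\]

\subsection{Proof of Theorem \ref{thm:general}}\label{sec:general}

In this section $z=0$. Write $F=\sum_iF_i*\beta_i$ by (DM). The assertions are linear in $F$, so it suffices to prove them for $F*\beta$ with $F\in\cS$ and $\beta\in C_c^\infty(G)$. Note that $\langle F*\beta\rangle=\langle F\rangle\int\beta$.

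The periods $F^J(g)$ and $F^c(g)$ converge absolutely and are continuous in $F$. Indeed, along each orbit the lattice and its dual each contain a vector of fixed length. So, as $h$ goes to infinity in a Siegel set of $\GL(m,\R)$ including its centre, the ratio of the extreme successive minima grows like a positive power of $\|h\|$ at least.

\begin{proof}[Proof of (i)]
The group $J(\R)$ is unimodular, and it is the stabilizer of $\xi_0=(e_N,e_{N-1}^t)$. The orbit of $\xi_0$ is the submanifold $\{vu=0,\ v\ne0,\ u\ne0\}$. The quotient measure on it is a positive multiple of $\delta(vu)\,dv\,du$. Choose a smooth $\Phi$, compactly supported in $\{v\ne0,\ u\ne0\}$, with
\begin{equation}\label{eq:Phi}
\Phi(\xi_0\cdot g)=\int_{J(\R)}\beta(jg)\,dj .
\end{equation}
Then $B_1(0)$ is a positive constant times $\int\beta$.

The constant term $\Theta^*_0(y)$ comes from the pairs with $vu=0$. Each is uniquely $(av_0,bu_0)$ with $a,b\ge1$ and $v_0,u_0$ primitive. The primitive pairs form the $\Gamma$-orbit of $\xi_0$. Hence
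\[
\Theta^*_0(y)=y^{N/2}\sum_{a,b\ge1}\int_{J(\R)\bs G}F^J(g)\,\Phi(a\sqrt y\,e_Ng,\ b\sqrt y\,g^{-1}e_{N-1}^t)\,dg .
\]
Replace $g$ by $\diag(1,\dots,1,b\sqrt y,(a\sqrt y)^{-1})g$. This multiplies the measure by $(aby)^{1-N}$. The diagonal matrix equals $t_{aby}$ up to a scalar and an element of $J(\R)$. Since $t_y$ normalizes $J(\R)$, equation \eqref{eq:Phi} gives
\[
\Theta^*_0(y)=y^{N/2}\sum_{k\ge1}d_2(k)(ky)^{1-N}(F*\beta)^J(t_{ky}).
\]
Put $w=s-1+N/2$. For $\Re(s)\gg1$ everything converges absolutely by \eqref{eq:decay}, and
\begin{equation}\label{eq:mellin}
\int_0^\infty\Theta_0^*(y)\,y^{s-1}\frac{dy}y=\zeta(w)^2R_{F*\beta}(w).
\end{equation}
We have $s(s-1)-\frac N2(\frac N2-1)=w(w-N+1)$. Integration by parts therefore yields
\begin{equation}\label{eq:key}
R(\Theta^\dagger,s)=w^2(w-N+1)^2\zeta(w)^2R_{F*\beta}(w).
\end{equation}
Since $(s-1)\zeta(2s)=(w-N/2)\zeta(2w-N+2)$, Lemma \ref{lem:RS} gives the continuation and the decay.

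Finally, \eqref{eq:split} and \eqref{eq:eis} show that
\[
\Theta^*_0(y)=y^{1-N/2}\bigl(C_1\log(1/y)+C_0\bigr)+O(1),\qquad C_1=N\frac{\zeta(N-1)}{\zeta(N)}\langle F\rangle B_1(0).
\]
By \eqref{eq:mellin}, the coefficient of $(w-N+1)^{-2}$ in $R_{F*\beta}(w)$ is $C_1/\zeta(N-1)^2$.
\end{proof}

\begin{proof}[Proof of (ii)]
The stabilizer of $\xi_1=(e_N,e_N^t)$ is $H=\GL(N-1,\R)$, and its orbit is $\{vu=1\}$. This time choose a smooth compactly supported $\Phi$ with $\Phi(\xi_1\cdot g)=\int_H\beta(hg)\,dh$. Then $B_1(1)$ is a positive constant times $\int\beta$.

Consider an integral pair with $vu=D$. Using $\Gamma$ we can make $v=ae_N$ with $a\ge1$. Then $u$ has last entry $k=D/a$. The stabilizer of $e_N$ acts on the other entries of $u$ by $\GL(N-1,\Z)$ and by translations in $k\Z^{N-1}$. So the $\Gamma$-orbits are represented by
\[
\bigl(ae_N,\ k(e_N+e_{N-1}/q)^t\bigr),\qquad ak=D,\quad q\mid k .
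\]
The stabilizer of this pair in $\Gamma$ is $n_q\Gamma^qn_q^{-1}$. A positive scalar multiple of $n_q$ carries the pair to $\sqrt D\,\xi_1$. Each $q|D$ occurs $d_2(D/q)$ times. Unfolding gives
\[
\Theta^*_D(1/D)=D^{-N/2}\sum_{q|D}d_2(D/q)\,(F*\beta)^q(1).
\]
Now insert \eqref{eq:split}. Apply \eqref{eq:eis} with $y=1/D$ to $E-I$, and Lemma \ref{lem:hecke} to $\Theta^\circ$. This gives \eqref{eq:level} with $\mathfrak a'=N\langle F\rangle B_1(1)$ and $\mathfrak b'=B_0(1)$.
\end{proof}

\subsection{From periods to moments}\label{sec:periods}

Let $m=N-2$, and embed $\GL(m)\subset\GL(N-1)\subset\GL(N)$ in the upper left corner. For a row $x$ of length $m$, let $p(x,a)$ be the identity matrix with its $(N-1)$-th row replaced by $(x,a,0)$. The cosets $U_{N-1}(\R)\,h\,p(x,a)$, with $h\in U_m(\R)\bs\GL(m,\R)$ and $a>0$, parametrize an open subset of $U_{N-1}(\R)\bs\GL(N-1,\R)$.

Let $\alpha\in C_c^\infty(\R^m\times\R_{>0})$. By (K) there is a $W_\infty$ whose restriction to $\GL(N-1,\R)$ is supported in that open set and satisfies
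\[
W_\infty(h\,p(x,a))=|\det h|^{1/2}\omega(h)\,\alpha(x,a).
\]
Let $\varphi\in\pi$ have Whittaker function $W=W_\infty W_\fin$. Then $|\varphi|^2\in\cS$. Put $\Psi(a)=\int_{\R^m}|\alpha(x,a)|^2dx$.

\begin{proposition}\label{prop:FJ}
We have $\displaystyle(|\varphi|^2)^J(t_y)=\sum_{q\ge1}\Psi(qy)\,q^{1-N}M_{N-2}(q)$.
\end{proposition}

\begin{proof}
Since $J(\A)=J(\Q)J(\R)J(\widehat\Z)$, the left side is an integral over $[J]$. Let $\varphi_\eta$, for $\eta\in\Q^{N-1}$, be the Fourier coefficients of $\varphi$ along the last column. By Parseval's formula the integral equals
\[
\int_{[\GL(m)]}\int_{(\A/\Q)^m}\sum_\eta|\varphi_\eta(p(x,1)\,h\,t_y)|^2\,dx\,dh .
\]
We have $\varphi_0=0$. If $\gamma\in\GL(N-1,\Q)$ has last row $\eta$, then $\varphi_\eta(g)=\varphi_*(\gamma g)$, where
\[
\varphi_*(g)=\sum_{\gamma'\in U_m(\Q)\bs\GL(m,\Q)}W(\gamma'g).
\]
Write $\eta=(\xi,q)$. The support of $W_\infty$ forces $q>0$, so we may take $\gamma=p(\xi,q)$. Note that
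\[
p(\xi,q)\,p(x,1)\,h=h\,p((\xi+qx)h,q).
\]
Combine the sum over $\xi$ with the integral over $x$, and change variables. We obtain
\[
\sum_{q\in\Q_{>0}}\int_{\A^m}\int_{[\GL(m)]}|\varphi_*(h\,p(x,q)\,t_y)|^2\,|\det h|^{-1}\,dh\,dx .
\]
At the real place $p(x,q)t_y=p(x,qy)$. So $\alpha(x_\infty,qy)$ factors out of $\varphi_*$, and the integral over $x_\infty$ gives $\Psi(qy)$.

Right invariance under the integral points of the last column forces $q\in\Z$ and $x_\fin\in\widehat\Z^m$. We have
\[
p(x+q\xi,q)=p(x,q)\,p(\xi,1),\qquad p(xk,q)=k^{-1}p(x,q)\,k\quad(k\in\GL(m,\widehat\Z)).
\]
Thus the integral over $h$ depends only on the $\GL(m,\widehat\Z)$-orbit of $x_\fin$ modulo $q$. The orbits are represented by $de_m$ with $cd=q$, and have measure $\phi_m(c)q^{-m}$. The identity
\[
\begin{pmatrix}1&0\\d&cd\end{pmatrix}=\begin{pmatrix}1&1/d\\0&1\end{pmatrix}\begin{pmatrix}c&0\\0&d\end{pmatrix}\begin{pmatrix}0&-1\\1&c\end{pmatrix}
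\]
shows that, with $\delta_c=\diag(1,\dots,1,c)\in\GL(m)$,
\[
|\det h|^{-1/2}W_\fin(h\,p(de_m,q))=|\det h|^{-1/2}\psi(h_{mm}/d)\,W_\fin(\diag(h\delta_c,d,1)).
\]
Translate $h$ on the right by the finite adelic matrix $d\,\delta_c^{-1}$. This does not change the integral over $[\GL(m)]$, and it turns the last expression into $q^{-1/2}\cW_{c,d}(h)$. So the orbit contributes $\Psi(qy)\,q^{-m-1}\phi_m(c)\|P_{c,d}\|^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $V(x)=x^{1-N}\Psi(x)$, with Mellin transform $\widetilde V$. All terms in Proposition \ref{prop:FJ} are nonnegative, so for $\Re(w)\gg1$
\begin{equation}\label{eq:ZV}
Z(w)\widetilde V(w)=R_{|\varphi|^2}(w).
\end{equation}
The function $\Psi$ can be the square of any real function in $C_c^\infty(0,\infty)$. These squares span $C_c^\infty(0,\infty)$, because $4f=(f+\chi)^2-(f-\chi)^2$ when $\chi=1$ on the support of $f$. By Theorem \ref{thm:general}(i), $\mathcal Q(w)Z(w)\widetilde V(w)$ is thus entire and rapidly decreasing in vertical strips for every $V$. At any given point some $\widetilde V$ is nonzero, so $\mathcal Q(w)Z(w)$ is entire.

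The left side of \eqref{eq:main} is $\frac1{2\pi i}\int Z(w)\widetilde V(w)Q^w\,dw$. In the half plane $\Re(w)\ge(N-1)/2$, both zeta functions in $\mathcal Q$ have arguments of real part at least $1$. Hence $1/\mathcal Q$ has polynomial growth there, and its only poles are a double pole at $N-1$ and a simple pole at $N/2$. Moving the contour to $\Re(w)=(N-1)/2$ gives \eqref{eq:main}. Under the Riemann hypothesis we may move it a further $1/4-\varepsilon$. Convergence for $\Re(w)>N-1$ follows from \eqref{eq:main}. Finally, $\mathfrak a>0$ by \eqref{eq:ZV}, since $\langle|\varphi|^2\rangle>0$ for $\alpha\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Now $m=N-1$. Use (K) to choose $\varphi$ with $W_\infty(\diag(h,1))=\omega(h)$. The Fourier expansion of $\varphi$ shows that $P_{q,1}(h)=\varphi(h\,n_{q,\fin})$. Replacing $n_q$ by $n_q^{-1}$ amounts to a right translation by $-1\in\GL(m,\widehat\Z)$, and so preserves the norm. For real $h$ we have $\varphi(h\,n_{q,\fin}^{-1})=\varphi(n_{q,\infty}h)$. Also $[\GL(m)]/K^q=\Gamma^q\bs\GL(m,\R)$, and $K^q$ has volume $1/\phi_m(q)$. Hence $M_{N-1}(q)=F^q(1)$ for $F=|\varphi|^2$, and Theorem \ref{thm:general}(ii) applies. The last assertion follows from $|\lambda_\rho(D)|\le d_2(D)D^{7/64}$ \cite{KimSarnak}.
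\end{proof}

\subsection{The secondary term}\label{sec:sec}

For $F\in\cS$ let $\mathfrak c(F)$ be the residue of $R_F(w)$ at $w=N/2$. By \eqref{eq:ZV}, $\mathfrak c$ is a positive multiple of $\mathfrak c(|\varphi|^2)$, where $\varphi$ is as in Proposition \ref{prop:FJ} with $\alpha\ne0$. Mellin inversion gives
\[
F^J(t_y)=\mathfrak a(F)\log(1/y)+\mathfrak b(F)+\mathfrak c(F)\,y^{N/2-1}+O_F(y^{(N-1)/2})\qquad(y\to0).
\]
The Banach--Steinhaus theorem, applied to the three coefficients in turn, shows that $\mathfrak c(F)$ is continuous on $\cS$. It is therefore determined by the values $\mathfrak c(F*\beta)$.

Let $\Phi$ be as in \eqref{eq:Phi}. Put $\nu=N(1+z)/2$ and $X_0=\binom{e_{N-1}}{e_N}$. Let $P\subset G$ be the parabolic subgroup that preserves the row space of $X_0$. Define
\[
f_z(g)=|\det g|^{1+z}\int_{\GL(2,\R)}\Phi^\sharp(bX_0g)|\det b|^\nu\,db,\qquad \mathcal E(g,z)=\sum_{\gamma\in(P\cap\Gamma)\bs\Gamma}f_z(\gamma g).
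\]
The integral converges for $\Re(\nu)>1$. The Eisenstein series converges for $\Re(\nu)>N$.

\begin{proposition}\label{prop:sec}
Up to a positive constant depending only on $N$ and the Haar measures, $\mathfrak c(F*\beta)$ is the value at $z=0$ of the continuation of
\begin{equation}\label{eq:SW}
\zeta(\nu)\zeta(\nu-1)\int_{\Gamma\bs G^1}F(g)\,\mathcal E(g,z)\,dg .
\end{equation}
\end{proposition}

\begin{proof}
Use the right side of \eqref{eq:theta}. The term $X=0$ is a pure power of $t$. So for $\Re(z)\gg1$ we have $\Theta=\Theta^{(1)}+\Theta^{(2)}$, where
\[
\Theta^{(r)}(\sigma,z)=\int_{\Gamma\bs G}F(g)|\det g|^{1+z}\sum_{\operatorname{rank}X=r}\Phi^\sharp(\sigma^{-1}Xg)\,dg .
\]
The matrices of rank one are $\gamma\binom{v'}0$, with $\gamma\in\SL(2,\Z)/\pm n(\Z)$ and $v'\ne0$. The part with $\gamma=1$ transforms by $y^{\nu}$ under $n(x)a(y)$, and $\nu=s_2$. Hence $\Delta-\lambda_2$ kills $\Theta^{(1)}$.

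The group $\SL(2,\Z)$ acts freely on the matrices of rank two. Unfold the integral of $\Theta^{(2)}$ over $\mathcal Y$, and put $b=t^{1/N}\sigma^{-1}$. Then write each rank two sublattice of $\Z^N$ as a sublattice of finite index in a primitive one. The sum over the index gives $\zeta(\nu)\zeta(\nu-1)$. Thus $\int_{\mathcal Y}\Theta^{(2)}$ is a positive constant times \eqref{eq:SW}.

The same calculation with absolute values shows that $\Theta^{(2)}$ and its derivatives are integrable. The derivatives then have integral zero, so
\[
\int_{\mathcal Y}\Theta^\dagger=\lambda_1\lambda_2\int_{\mathcal Y}\Theta^{(2)} .
\]
The left side is entire in $z$, and $\lambda_1\lambda_2>0$ at $z=0$. By \eqref{eq:key} and Lemma \ref{lem:RS}, its value at $z=0$ is a positive constant times $\mathfrak c(F*\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sec}]
Let $N=3$, $F=|\varphi|^2$ and $s=(1+z)/2$, so that $\nu=3s$. The function $f_z$ transforms by the $s$-th power of the modulus character of $P$. By Rankin--Selberg unfolding \cite{JS}, the expression \eqref{eq:SW} is a positive constant times
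\[
\zeta(3s-1)\,L(s,\pi\times\widetilde\pi)\int_{\R_{>0}U_3(\R)\bs G}|W_\infty(g)|^2f_z(g)\,dg .
\]
Since $\pi_\infty$ is tempered, the integral converges absolutely near $z=0$. Call its value there $\kappa(\beta)$. Then $\mathfrak c(F*\beta)$ is a fixed positive constant times
\[
\zeta(\tfrac12)^2\,L(\tfrac12,\pi,\mathrm{Ad})\,\kappa(\beta).
\]
Let $\beta\ge0$ run through an approximate identity, so that $\mathfrak c(F*\beta)\to\mathfrak c(F)$. It remains to bound $\kappa(\beta)$ below by a positive number.

Let $L$ be the plane spanned by $e_2$ and $e_3$. Up to the normalization of $db$,
\[
f_0(1)=\int_L\int_L\Phi^\sharp\binom{v'}v\,|v\wedge v'|^{-1/2}\,dv'\,dv .
\]
Write $v'=t_1v+t_2v^\perp$, where $v^\perp\in L$ and $v\wedge v^\perp=1$. The function $|t|^{-1/2}$ is its own Fourier transform. Hence
\[
f_0(1)=\int_L\int_{\R^3}\Phi(v,u)\,\delta(vu)\,|v^\perp u|^{-1/2}\,du\,dv .
\]
Replacing $\Phi$ by its translate by $g$ gives $f_0(g)$. By \eqref{eq:Phi} it follows that $f_0(g)=\int_G\beta(xg)\,d\rho(x)$, for a positive Radon measure $\rho$ independent of $\beta$. The support of $\rho$ is $\{x:e_3x\in L\}$, which contains $\GL(2,\R)$.

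Choose $g_0\in\GL(2,\R)$ with $W_\infty(g_0)\ne0$. Choose $\chi\ge0$ in $C_c(G)$ with $\chi(g_0)>0$, so small that its integral over each coset $\R_{>0}U_3(\R)g$ is at most $|W_\infty(g)|^2$. Since $f_0\ge0$,
\[
\kappa(\beta)\ge\int_G\chi(g)f_0(g)\,dg=\iint\chi(x^{-1}g)\beta(g)\,dg\,d\rho(x)\longrightarrow\int\chi(x^{-1})\,d\rho(x)>0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{CFKRS}
\small
\bibitem[Bl]{Blomer} V. Blomer, \emph{Period integrals and Rankin--Selberg $L$-functions on $\GL(n)$}, Geom. Funct. Anal. 22 (2012).
\bibitem[BM]{BM} F. Brumley and D. Mili\'cevi\'c, \emph{Counting cusp forms by analytic conductor}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem[CL]{CL} V. Chandee and X. Li, \emph{The sixth moment of automorphic $L$-functions}, Algebra Number Theory 11 (2017).
\bibitem[CLMR]{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{The sixth moment of Dirichlet $L$-functions at the central point}, preprint (2024).
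\bibitem[Co]{Cogdell} J. W. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, Fields Inst. Monogr. 20 (2004).
\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[CIS1]{CIS1} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. 22 (2012).
\bibitem[CIS2]{CIS2} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Critical zeros of Dirichlet $L$-functions}, J. Reine Angew. Math. 681 (2013).
\bibitem[DGG]{DGG} A. Diaconu, P. Garrett and D. Goldfeld, \emph{Moments for $L$-functions for $\GL_r\times\GL_{r-1}$}, in Contributions in Analytic and Algebraic Number Theory, Springer (2012).
\bibitem[DGH]{DGH} A. Diaconu, D. Goldfeld and J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. 139 (2003).
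\bibitem[DW]{DW} A. Diaconu and I. Whitehead, \emph{On the third moment of $L(\frac12,\chi_d)$ II: the number field case}, J. Eur. Math. Soc. 23 (2021).
\bibitem[DM]{DM} J. Dixmier and P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{An asymptotic series for the mean value of Dirichlet $L$-functions}, Comment. Math. Helv. 56 (1981).
\bibitem[Jac]{Jacquet} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem[JPSS1]{JPSS1} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).
\bibitem[JPSS2]{JPSS2} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
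\bibitem[Jan]{Jana} S. Jana, \emph{The second moment of $\GL(n)\times\GL(n)$ Rankin--Selberg $L$-functions}, Forum Math. Sigma 10 (2022).
\bibitem[Ke]{Kemarsky} A. Kemarsky, \emph{A note on the Kirillov model for representations of $\GL_n(\C)$}, C. R. Math. Acad. Sci. Paris 353 (2015).
\bibitem[KiS]{KimSarnak} H. Kim and P. Sarnak, Appendix 2 to H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[KZ]{KZ} E. M. K{\i}ral and F. Zhou, \emph{The Voronoi formula and double Dirichlet series}, Algebra Number Theory 10 (2016).
\bibitem[KoS]{KS} W. Kohnen and N.-P. Skoruppa, \emph{A certain Dirichlet series attached to Siegel modular forms of degree two}, Invent. Math. 95 (1989).
\bibitem[KR]{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
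\bibitem[LLY]{LLY} X. Li, S.-C. Liu and M. P. Young, \emph{The $L^2$ restriction norm of a Maass form on $\SL_{n+1}(\Z)$}, Math. Ann. 371 (2018).
\bibitem[Ma]{Matringe} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013).
\bibitem[MS1]{MS1} S. D. Miller and W. Schmid, \emph{Summation formulas, from Poisson and Voronoi to the present}, arXiv:math/0304187.
\bibitem[MS2]{MS2} S. D. Miller and W. Schmid, \emph{Automorphic distributions, $L$-functions, and Voronoi summation for $\GL(3)$}, Ann. of Math. 164 (2006).
\bibitem[Mi]{Miyauchi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).
\bibitem[Za]{Zagier} D. Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\end{thebibliography}
\end{document}
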